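\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\overline\sigma}
\newcommand{\by}{\overline y}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Global controllability to trajectories for non-homogeneous incompressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the density dependent incompressible Navier-Stokes equations in dimensions $2$ and $3$, controlled on the whole boundary, are globally exactly controllable to smooth trajectories in any positive time. For such controls and targets, this removes both the smallness of the data and the geometric condition on the target flow from the theorem of Badra, Ervedoza and Guerrero. The controlled solutions are strong for data near any smooth state. When mass is conserved, every initial density bounded above and away from zero is allowed, with strong solutions in dimension $2$ and weak ones in dimension $3$. The proof rests on a controllability result for the non-homogeneous Euler equations with arbitrary density contrast, which we obtain from Lie brackets of Darcy flows and a completeness theorem of Calder\'on type.
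\end{abstract}

\section{Introduction}

This article studies the global exact controllability of a viscous incompressible fluid with variable density.

\medskip
{\bf Setting and main results.}
Let $d\in\{2,3\}$, let $\Omega\subset\R^d$ be a smooth bounded domain, and let $T,\nu>0$. In $\Omega_T=(0,T)\times\Omega$ we consider
\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_t\sigma+\dv(\sigma y)&=\overline f_\sigma,\\
\sigma(\partial_ty+y\cdot\nabla y)-\nu\Delta y+\nabla q&=\overline f_y,\\
\dv y&=0,
\end{aligned}\right.
\end{equation}
with given source terms. The target is a solution $(\bs,\by,\overline q)$ of \eqref{NS} such that
\begin{equation}\label{Target}
(\bs,\by,\overline q)\in C^\infty(\overline{\Omega_T}),\qquad \inf\bs>0.
\end{equation}
Given $(\sigma_0,y_0)$, we look for a solution of \eqref{NS} with
\begin{equation}\label{Ends}
(\sigma,y)(0)=(\sigma_0,y_0),\qquad(\sigma,y)(T)=(\bs,\by)(T)\qquad\text{in }\Omega.
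\end{equation}
The controls are the trace of $y$ on $\partial\Omega$ and the trace of $\sigma$ on the inflow part of $\partial\Omega$ (see \cite{Boyer}), so they do not appear in the equations. We always require $\sigma\in L^\infty(\Omega_T)\cap C([0,T];L^2(\Omega))$ and $\inf\sigma>0$. A solution is called \emph{strong} if $y\in H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^2(\Omega))$.

Badra, Ervedoza and Guerrero \cite{BEG} solved this problem under two hypotheses: $(\sigma_0,y_0)$ is close to $(\bs,\by)(0)$ in $L^\infty\times H^1$, and the flow of $\by$ carries every point of $\overline\Omega$ out of $\overline\Omega$ before time $T$. Our first result needs neither.

\begin{theorem}\label{Main}
Assume \eqref{Target}. Let $(\sigma_*,y_*)\in C^\infty(\overline\Omega)$ be any state with $\inf\sigma_*>0$ and $\dv y_*=0$. There exists $\delta>0$ such that, for all $(\sigma_0,y_0)$ satisfying $\dv y_0=0$ and
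\[
\norm{\sigma_0-\sigma_*}_{L^\infty(\Omega)}+\norm{y_0-y_*}_{H^1(\Omega)}\le\delta,
\]
problem \eqref{NS}, \eqref{Ends} has a strong solution.
\end{theorem}

In the physical case where mass is conserved, the initial density may have large discontinuities.

\begin{theorem}\label{Rough}
Assume \eqref{Target} and $\overline f_\sigma=0$. Let $\sigma_0\in L^\infty(\Omega)$ satisfy $\inf\sigma_0>0$. Let $y_0\in H^1(\Omega)$ be divergence free, with zero flux through each component of $\partial\Omega$. If $d=2$, problem \eqref{NS}, \eqref{Ends} has a strong solution. If $d=3$, it has a weak solution with $y\in C_w([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))$, which is strong on $(T/2,T)$.
\end{theorem}

The flux condition is automatic if $\partial\Omega$ is connected. The weak part of the trajectory consists of the restrictions to $\Omega$ of finitely many successive Leray-type solutions on a torus, each satisfying the energy inequality.

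\medskip
{\bf Strategy of the proof.}
As usual in Coron's return method, we use velocities of size $1/\eps$ during a time $\eps$, which leads to the Euler equations. This scaling leaves the density unchanged. One therefore has to expel a perfect fluid with large density variations, although every acceleration creates vorticity and no small parameter prevents blow-up.

We observe that a fluid which is accelerated fast enough follows Darcy's law $\sigma y=\nabla\phi$. This is a control system without drift. Its first Lie brackets are quadratic in solutions of $\dv(\sigma^{-1}\nabla\phi)=0$, and the methods of the Calder\'on problem show that they give all the missing directions. The fluid can thus be moved out almost rigidly.

From this inviscid motion we build an approximate solution of \eqref{NS}, \eqref{Ends} with an error $O(\eps^8)$. The theorem of \cite{BEG} cannot be used to correct it, since the neighborhood it provides depends on $\eps$. We control the linearized equations at a cost polynomial in $1/\eps$ instead, treating separately the frequencies below and above $\eps^{-1/2}$. A fixed point argument gives Theorem \ref{Main}. Theorem \ref{Rough} is reduced to Theorem \ref{Main} by a finite sequence of uniform accelerations.

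\medskip
{\bf Related references and comments.}
The closest earlier result is \cite{BEG}, whose preprint treats $d=2$ and whose published version includes $d=3$. Its authors point out that the target $(1,0)$ can be handled by a return trajectory, and suggest that their geometric condition might be avoided in some cases. To our knowledge, even local controllability to a fluid at rest with a general smooth density was not known. Other control problems for \eqref{NS} are discussed in \cite{FC}.

For constant density, global results are due to Coron \cite{Coron} and Glass \cite{Glass} for perfect fluids, and to Coron and Fursikov \cite{CF}, Fursikov and Imanuvilov \cite{FI99}, and Coron, Marbach and Sueur \cite{CMS} for viscous ones. For Boussinesq systems, where the scaling does make the coupling small, see \cite{FI99,FCSS,Bouss}.

We borrow several tools. The Lagrangian framework is that of \cite{EM,Marsden}. Lie brackets on groups of diffeomorphisms are a classical tool (see e.g.\ \cite{AK}), and quadratic effects of potential flows are used in \cite{GKS} to steer a rigid body. Appendix \ref{AppA} adapts arguments of \cite{Calderon,SU,Sun,Bukhgeim,GT}. The gluing of forward and backward solutions comes from \cite{EGGP,BEG}, and the Carleman computation follows \cite{FI96,BEG}.

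Two features of \cite{BEG} are not recovered. There, the target is only $C^2$, and the control may vanish on a part of the boundary where the target is strictly outgoing. We do not know whether our results hold in that generality, nor whether the solution in Theorem \ref{Rough} can always be taken strong when $d=3$.

\medskip
{\bf Notations.}
We write $B_r$ for the ball of radius $r$ centered at $0$. After a dilation, $\overline\Omega\subset B_1$. We set $\T=\R^d/40\mathbb Z^d$ and extend $\bs,\by,\overline f_y$ smoothly to $\T$, with $\bs>0$ and with $\bs-1$, $\by$, $\overline f_y$ supported in $B_1$. The extension of $\by$ need not be divergence free. Space norms are taken on $\T$ unless specified, and $L^pH^k$ stands for $L^p$ in time with values in $H^k$. We set $(\rot a)_{ki}=\partial_ka_i-\partial_ia_k$ and $(\dv\Psi)_i=\partial_j\Psi_{ij}$. The sign $\equiv$ means equality up to a gradient in the momentum equation.

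\medskip
{\bf Outline.}
Section \ref{SecEuler} deals with the Euler equations and Section \ref{SecLin} with the linearized viscous equations. The two theorems are proved in Sections \ref{SecMain} and \ref{SecRough}. The appendices contain the proofs of two technical results.

\section{Controlling the inviscid fluid}\label{SecEuler}

\subsection{Statement of the result}

\begin{theorem}\label{Euler}
Let $\sigma_a,\sigma_b\in C^\infty(\overline\Omega)$ be positive. There is a pair $(S,U)$ on $[0,1]\times\T$, continuous and $C^\infty$ on each closed piece of a finite partition of $[0,1]$, with $S>0$ and $\dv U=0$, such that
\begin{gather}
\partial_\tau S+U\cdot\nabla S=0,\qquad S(\partial_\tau U+U\cdot\nabla U)\equiv0\qquad\text{in }(0,1)\times\Omega,\label{EulerEq}\\
(S,U)(0)=(\sigma_a,0),\qquad(S,U)(1)=(\sigma_b,0)\qquad\text{in }\Omega,\notag\\
(S,U)=(1,30e_1)\qquad\text{in }I\times\T,\quad I=[1/3,2/3].\label{Uniform}
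\end{gather}
\end{theorem}

\subsection{Lagrangian formulation}

Extend $\sigma_a$ to a smooth positive function on $\T$, equal to $1$ outside $B_2$. Our controls are forces in $\mathcal G=C_c^\infty(\T\setminus\overline{B_1};\R^d)$. For a positive $\rho\in H^{16}$, let $w=\D_\rho g$ be the solution of
\[
\rho w+\nabla p=g,\qquad\dv w=0\qquad\text{in }\T.
\]
By elliptic regularity, $\D_\rho$ is bounded on $H^{16}$.

Let $\mathcal D$ be the set of maps $X\in{\rm id}+H^{16}$ with $\det\nabla X>0$. It is open and consists of diffeomorphisms of $\T$. For $X\in\mathcal D$ and $Y\in H^{16}$, put $\rho=\sigma_a\circ X^{-1}$, $u=Y\circ X^{-1}$, and
\[
V_g(X)=(\D_\rho g)\circ X,\qquad Q(X,Y)=a\circ X,
\]
where $\rho a\equiv0$ and $\dv a={\rm tr}\,(\nabla u)^2-(\dv u)^2$. This last function has zero mean, so $a$ is well defined. Suppose that
\begin{equation}\label{Lag}
\ddot X=Q(X,\dot X)+V_{g(\tau)}(X),\qquad X(0)={\rm id},\quad\dot X(0)=0,
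\end{equation}
with $g(\tau)\in\mathcal G$. Then $u=\dot X\circ X^{-1}$ satisfies $(\partial_\tau+u\cdot\nabla)\dv u=-(\dv u)^2$. Hence $\dv u=0$, and $(\rho,u)$ solves the equations \eqref{EulerEq} in $B_1$.

\begin{lemma}\label{Smooth}
The maps $Q$ and $V_g$, $g\in\mathcal G$, are $C^\infty$ with values in $H^{16}$. If $g,g'\in\mathcal G$, $w=\D_\rho g$ and $w'=\D_\rho g'$, then
\begin{equation}\label{Bracket}
[V_g,V_{g'}](X)=\big(\D_\rho b(w,w')\big)\circ X,\qquad b(w,w')=w\cdot\nabla(\rho w')-w'\cdot\nabla(\rho w).
\end{equation}
\end{lemma}

\begin{proof}
Define $L_X:H^{16}\to H^{15}\times H^{15}\times\R^d$ by
\[
L_X(a\circ X)=\Big((\dv a)\circ X,\ (\rot(\rho a))\circ X,\ \int_\T\rho a\Big).
\]
By the chain rule, its coefficients involve only $\sigma_a$, $\nabla\sigma_a$, $(\nabla X)^{-1}$ and $\det\nabla X$. So $L_X$ depends smoothly on $X$. It has closed range by the div-curl estimate. It is injective, because $L_X(a\circ X)=0$ implies $\rho a\equiv0$ and $\int\rho|a|^2=0$. Thus $(L_X^*L_X)^{-1}L_X^*$ is a smooth left inverse. The first claim follows, since
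\[
L_XV_g(X)=\Big(0,(\rot g)\circ X,\int_\T g\Big),\qquad L_XQ(X,Y)=\big(({\rm tr}\,(\nabla u)^2-(\dv u)^2)\circ X,0,0\big)
\]
are smooth in $(X,Y)$.

When $X$ varies in the direction $V_g(X)$, the variation of $\rho$ is $-w\cdot\nabla\rho$. The variation $\dot w'$ of $w'$ is then divergence free and satisfies $\rho\dot w'\equiv(w\cdot\nabla\rho)w'$, and $DV_{g'}V_g=(\dot w'+w\cdot\nabla w')\circ X$. Subtracting the symmetric expression, we find $[V_g,V_{g'}]=W\circ X$ with $\dv W=0$ and $\rho W\equiv b(w,w')$.
\end{proof}

The key fact is the following, proved in Appendix \ref{AppA}.

\begin{theorem}\label{Dense}
For every positive $\rho\in H^{16}$, the fields $\D_\rho g$ and $\D_\rho b(\D_\rho g,\D_\rho g')$, with $g,g'\in\mathcal G$, span a dense subspace of $\{w\in H^{16}:\dv w=0\}$.
\end{theorem}

\subsection{Proof of Theorem \ref{Euler}}

{\bf Controlling Darcy's law.}
Fix $\eta>0$ so small that every map within $H^{16}$-distance $30\eta$ of a translation belongs to $\mathcal D$ and is within uniform distance $1$ of that translation. By Theorem \ref{Dense}, each point of $\mathcal D$ has a neighborhood on which some finite linear combination of the fields $V_g$ and $[V_g,V_{g'}]$ is within $\eta$ of the constant $e_1$. A locally finite, locally Lipschitz partition of unity patches these combinations into a locally Lipschitz field $Z$ on $\mathcal D$ with $\norm{Z-e_1}_{H^{16}}\le\eta$.

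The solution of $X_1'=Z(X_1)$, $X_1(0)={\rm id}$, has bounded speed and stays within $\eta t$ of ${\rm id}+te_1$. It therefore exists on $[0,10]$. Its image is compact, so it solves an equation
\[
X_1'=\sum_ia_i(t)V_{g_i}(X_1)+\sum_{i,j}a_{ij}(t)[V_{g_i},V_{g_j}](X_1)
\]
with finite sums and continuous coefficients. On a neighborhood of this image, the $V_{g_i}$ have bounded derivatives up to order three. There, the successive flows of $V_{g_i},V_{g_j},-V_{g_i},-V_{g_j}$, each for a time $\sqrt h$, compose to ${\rm Id}+h[V_{g_i},V_{g_j}]+O(h^{3/2})$. Products of flows of the $\pm V_{g_i}$ thus give a one-step scheme for this equation with local error $o(h)$, which converges by Gronwall's lemma.

Since $V_g$ is linear in $g$, we obtain a piecewise constant control $g(t)\in{\rm span}(g_i)$ such that the solution of
\[
X_2'=V_{g(t)}(X_2),\qquad X_2(0)={\rm id},
\]
ends, at $t=10$, at distance less than $20\eta$ from ${\rm id}+10e_1$. By approximation in $L^1(0,10)$, we may take $g$ smooth, with $g(0)=0$.

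\smallskip
{\bf From Darcy's law to the Euler equations.}
For $\Lambda>0$, consider
\[
X''=Q(X,X')+\Lambda\big(V_{g(t)}(X)-X'\big),\qquad X(0)={\rm id},\quad X'(0)=0,
\]
and set $P=X'-V_{g(t)}(X)$. Then $P(0)=0$ and
\[
P'+\Lambda P=Q(X,X')-V_{\partial_tg}(X)-DV_g(X)X'.
\]
As long as $X$ stays near $X_2$ and $\norm P_{H^{16}}\le1$, the right-hand side is bounded independently of $\Lambda$. Hence $P=O(1/\Lambda)$, and $X-X_2=O(1/\Lambda)$ by Gronwall's lemma. For large $\Lambda$, the solution thus exists on $[0,10]$, and $|X(10,x)-x-10e_1|\le1$.

Now use the time $\tau=(1-e^{-\Lambda t})/\Lambda$. We have $\dot X=e^{\Lambda t}X'$ and $\ddot X=e^{2\Lambda t}(X''+\Lambda X')$. As $Q$ is quadratic in its second argument, $X$ solves \eqref{Lag} with the force $\Lambda e^{2\Lambda t}g(t)$.

This solution is $C^\infty$ in $x$. Indeed, $X(\tau,\cdot+h)-h$ solves the same Cauchy problem with $\sigma_a$ and $g$ translated by $h\in\R^d$, and that problem depends smoothly on $h$ by the proof of Lemma \ref{Smooth}. We have found a smooth solution in $\overline{B_1}$ which starts from $(\sigma_a,0)$ and ends with density $1$.

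\smallskip
{\bf Stopping the fluid.}
By extending a potential, one defines a continuous linear extension operator from smooth divergence free fields on $\overline{B_1}$ to smooth divergence free fields supported in $B_2$. Extend the final velocity in this way, and let $v$ solve the homogeneous Euler equations on $\T$ with this datum. On a short interval $[0,h]$, $v$ is smooth and $\rot v$ is supported in $B_3$.

Take a smooth $c$ with $c(0)=c'(0)=0$ and $c(h)=10$. The field $v(\tau,x-c(\tau)e_1)+c'(\tau)e_1$ solves the homogeneous Euler equations in $B_1$, and at time $h$ it is a harmonic gradient there. Every time-dependent multiple of a harmonic gradient is again a solution, so we can reach the state $(1,0)$.

Extend $U$ and $\log S$ from $\overline{B_1}$ to $\T$ by fixed linear operators. The final state is then $(1,0)$ on all of $\T$. Do the same for $\sigma_b$. The equations are invariant under $(S,U)(\tau)\mapsto(S,kU)(k\tau+k')$ for $k\ne0$, so we can place the first solution on $[0,1/4]$ and the reversed second one on $[3/4,1]$. We join them by a solution $(1,c_1(\tau)e_1)$ with $c_1=30$ on $I$. \qed

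\section{Controlling the linearized equations}\label{SecLin}

Fix $(S,U)$ given by Theorem \ref{Euler} for $\sigma_a=\sigma_*$ and $\sigma_b=\bs(0)$. Let $D=\partial_\tau+U\cdot\nabla$. For $z=(r,v)$ with $\dv v=0$, and $\eps\ge0$, set
\[
\mathcal L_\eps z=\big(Dr+v\cdot\nabla S,\ \ S(Dv+v\cdot\nabla U)+rDU-\eps\nu\Delta v\big).
\]

\subsection{Forward and backward solutions}

Let $\Phi_\tau$ be the flow of $U$ with $\Phi_1={\rm id}$, and set $\tilde z=(\tilde r,\tilde v)=(r\circ\Phi,(\nabla\Phi)^{-1}v\circ\Phi)$. Since $\Phi$ preserves volume, $\tilde v$ is divergence free if and only if $v$ is. Also $(Dv-v\cdot\nabla U)\circ\Phi=\nabla\Phi\,\partial_\tau\tilde v$. Applying $\D_S$ to the momentum equation, we see that $\mathcal L_\eps z\equiv g$ on $\T$ is equivalent to
\begin{equation}\label{ODE}
\partial_\tau\tilde z=\mathcal B\tilde z+\eps\mathcal A\tilde z+\mathcal C(g\circ\Phi).
\end{equation}
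Here $\mathcal A,\mathcal B,\mathcal C$ are pseudodifferential operators of orders $2,0,0$, uniformly in $\tau$, whose ranges consist of pairs with divergence free second component. Indeed, $\D_S$ has order $0$, and these classes are invariant under diffeomorphisms. In particular, for $\eps=0$, \eqref{ODE} can be solved in both directions of time in every $H^k$.

\begin{lemma}\label{Glue}
There are operators $\mathcal K(\tau)$ on pairs $(r,v)$ with $\dv v=0$, equal to $0$ for $\tau\le1/3$ and to the identity for $\tau\ge2/3$, with the following properties. They are uniformly bounded on each $H^k$, and $\partial_\tau\mathcal K$ is uniformly bounded from $H^{k+1}$ to $H^k$. If $\mathcal L_\eps z_\pm\equiv g+E_\pm$ on $\T$, then $z=z_-+\mathcal K(z_+-z_-)$ satisfies $\mathcal L_\eps z\equiv g+E$ in $B_1$, where
\[
\norm E_{L^2((0,1)\times B_1)}\le C\sum_\pm\big(\norm{E_\pm}_{L^2L^2}+\eps\norm{z_\pm}_{L^2H^1}\big).
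\]
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B_3)$ with $\chi=1$ on $B_2$. If $v$ has mean $\overline v$, the antisymmetric matrix
\[
\Psi_{ij}=\Delta^{-1}(\partial_jv_i-\partial_iv_j)+(\overline v_ix_j-\overline v_jx_i)/(d-1)
\]
satisfies $\dv\Psi=v$ in $B_3$. Put $K(r,v)=(\chi r,\dv(\chi\Psi))$. Then $K$ is bounded on each $H^k$, and $[\Delta,K]$ maps $H^1$ to $L^2$.

Let $K_\tau$ be the translate of $K$ centered at $(30\tau-20)e_1$, and let $\mathcal K=\alpha K_\tau+\beta({\rm Id}-K_\tau)$. Here the smooth functions $\alpha(\tau)$ and $\beta(\tau)$ pass from $0$ to $1$ on the first and on the last tenth of $I$, respectively. For $\tau\in I$, we have $\mathcal Kz=K_\tau z$ in $B_1$. By \eqref{Uniform}, on $I$ the operator $K_\tau$ commutes with $D$, and $\mathcal L_\eps z=(Dr,Dv-\eps\nu\Delta v)$. In particular $\mathcal L_\eps(z_+-z_-)$ is obtained there from $E_+-E_-$ by the Leray projection. The estimate follows.
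\end{proof}

\subsection{An approximate trajectory}

For $t=\eps\tau$ and $(S^\eps,U^\eps)(\tau)=(\sigma,\eps y)(t)$, the first two equations of \eqref{NS} become
\begin{equation}\label{Scaled}
\partial_\tau S^\eps+U^\eps\cdot\nabla S^\eps=\eps\overline f_\sigma(\eps\tau),\qquad
S^\eps(\partial_\tau U^\eps+U^\eps\cdot\nabla U^\eps)-\eps\nu\Delta U^\eps\equiv\eps^2\overline f_y(\eps\tau).
\end{equation}

\begin{proposition}\label{Approx}
There are pairs $(S^\eps,U^\eps)$, equal to $(S,U)+O(\eps)$ in $W^{1,\infty}(0,1;C^k(\T))$ for all $k$, with the following properties in $\Omega$. They satisfy $\dv U^\eps=0$, take the values $(\sigma_*,\eps y_*)$ at $\tau=0$ and $(\bs(\eps),\eps\by(\eps))$ at $\tau=1$, and solve \eqref{Scaled} up to an error $O(\eps^8)$ in $L^\infty$.
\end{proposition}

\begin{proof}
We work in $\overline\Omega$, and all estimates hold with any number of space derivatives. Add to $(S,U)$ the affine function of $\tau$ which gives the required end values. This correction is $O(\eps)$, and so is the error in \eqref{Scaled}.

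Suppose that the error is $g=O(\eps^n)$ with $n\ge1$. Extend $g$ to $\T$ and solve $\mathcal L_0z_\pm\equiv-g$ with $z_-(0)=0$ and $z_+(1)=0$. Lemma \ref{Glue} gives $z$, vanishing at both ends, with $\mathcal L_0z\equiv-g$ in $B_1$ and $z,\partial_\tau z=O(\eps^n)$. After adding $z$, the error is $O(\eps^{n+1})$. We stop when it is $O(\eps^8)$, and extend the total correction from $\overline\Omega$ to $\T$ by a fixed extension operator.
\end{proof}

Define $(\sigma^\eps,y^\eps)(t)=(S^\eps,U^\eps/\eps)(t/\eps)$ for $t<\eps$, and $(\sigma^\eps,y^\eps)=(\bs,\by)$ for $t\ge\eps$. This pair is continuous in $\Omega_T$. With $D^\eps=\partial_t+y^\eps\cdot\nabla$, the linearized operators are
\[
L_1(\rho,u)=D^\eps\rho+u\cdot\nabla\sigma^\eps,\qquad
L_2(\rho,u)=\sigma^\eps(D^\eps u+u\cdot\nabla y^\eps)+\rho D^\eps y^\eps-\nu\Delta u.
\]
We write $\overline L_1,\overline L_2$ for the same operators around $(\bs,\by)$ on all of $(0,T)$.

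\subsection{Statement of the result}

The next lemma, proved in Appendix \ref{AppB}, fixes the weights. It imposes no initial condition, which is why it needs no geometric hypothesis.

\begin{lemma}\label{Slow}
There are a smooth function $\varphi\ge0$ on $[0,T)\times\overline\Omega$ and a smooth increasing function $\omega\ge1$ on $[0,T)$, with $e^\varphi\le\omega^2$ and $\omega(t)\to\infty$ as $t\to T$, and a linear map $f\mapsto(\rho,u,E)$ defined for $e^\varphi f\in L^2(\Omega_T)$, such that
\begin{gather*}
\dv u=0,\quad\overline L_1(\rho,u)=0\quad\text{in }(0,T)\times\T,\qquad\overline L_2(\rho,u)\equiv f+E\quad\text{in }\Omega_T,\\
\norm{e^\varphi E}_{L^2(\Omega_T)}\le\tfrac14\norm{e^\varphi f}_{L^2(\Omega_T)},\qquad\norm{(\rho,u)}_{\mathcal X}\le C\norm{e^\varphi f}_{L^2(\Omega_T)},
\end{gather*}
where
\[
\norm{(\rho,u)}_{\mathcal X}=\norm{\omega\rho}_{L^\infty H^2}+\norm{\partial_t\rho}_{L^2L^2}+\norm{\omega u}_{L^2H^2\cap L^\infty H^1}+\norm{\omega\partial_tu}_{L^2L^2}.
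\]
\end{lemma}

Elements of $\mathcal X$ vanish at $t=T$. Source terms are measured in the Hilbert space $\mathcal F$ with norm
\[
\norm f_{\mathcal F}^2=\eps^3\norm f^2_{L^2((0,\eps)\times\Omega)}+\norm{e^\varphi f}^2_{L^2((\eps,T)\times\Omega)}.
\]

\begin{theorem}\label{Linear}
Let $\eta>0$. For all small enough $\eps$, there is a linear map $f\mapsto(\rho,u,\mathcal Rf)$ on $\mathcal F$ such that $\dv u=0$, $(\rho,u)(0)=0$, and
\begin{gather*}
\norm{(\rho,u)}_{\mathcal X}\le\eps^{-3}\norm f_{\mathcal F},\\
L_1(\rho,u)=0\ \text{ for }t>\eps,\qquad\norm{L_1(\rho,u)}_{L^1(0,\eps;L^2(B_1))}\le\eta\norm f_{\mathcal F},\\
L_2(\rho,u)\equiv f+\mathcal Rf\ \text{ in }\Omega_T,\qquad\norm{\mathcal Rf}_{\mathcal F}\le\tfrac12\norm f_{\mathcal F}.
\end{gather*}
\end{theorem}

\subsection{Proof of Theorem \ref{Linear}}

Every step is linear in $f$, and we take $\norm f_{\mathcal F}=1$. On $(0,\eps)$ we use the unknown $z(\tau)=(\rho,\eps u)(\eps\tau)$ and the source $g(\tau)=\eps^21_\Omega f(\eps\tau)$, so that $\norm g_{L^2L^2}\le1$. Let $M$ be large, let $N=(M/\eps)^{1/2}$, and let $\Pi_N$ be the Fourier projection on $|\xi|\le N$. Constants $C$ and symbols $O(\cdot)$ are independent of $M$ and $\eps$, while $C_M$ may depend on $M$.

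\smallskip
{\bf A damped forward problem.}
On $(0,1)\times\T$, solve
\[
SDv_1-\eps\nu\Delta v_1+M\Pi_Nv_1\equiv g,\qquad\dv v_1=0,\qquad v_1(0)=0.
\]
We have $\eps\norm{\nabla v}_{L^2}^2+M\norm{\Pi_Nv}_{L^2}^2\ge M\norm v_{L^2}^2$. For large $M$, multiplication by $v_1$ therefore gives
\begin{equation}\label{v1a}
M\norm{v_1}_{L^2L^2}+\norm{v_1}_{L^\infty L^2}+\eps^{1/2}\norm{v_1}_{L^2H^1}\le C.
\end{equation}
Treat $SU\cdot\nabla v_1$ and $M\Pi_Nv_1$ as sources, multiply by $\partial_\tau v_1$, and use the stationary Stokes estimate. This gives
\begin{equation}\label{v1b}
\norm{\partial_\tau v_1}_{L^2L^2}+\eps^{1/2}\norm{v_1}_{L^\infty H^1}+\eps\norm{v_1}_{L^2H^2}\le C\eps^{-1/2}.
\end{equation}
By \eqref{v1a}, $z_1=(0,v_1)$ satisfies $\mathcal L_\eps z_1\equiv(0,g-M\Pi_Nv_1)+O(1/M)$ in $L^2L^2$.

\smallskip
{\bf Dissipation of the high frequencies.}
Let $a=\eps^{-1}({\rm Id}-\Pi_N)v_1(1)$. Then
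\[
\norm a_{L^2}\le C\eps^{-1},\qquad\norm a_{H^{-3}}\le C\eps^{-1}N^{-3},\qquad\norm a_{H^1}\le C\eps^{-2}.
\]
On $(\eps,T)\times\T$, solve $\overline L_2(0,\check u)\equiv0$, $\dv\check u=0$, $\check u(\eps)=a$. This Oseen system has smooth coefficients independent of $\eps$. By the usual energy estimates, its evolution over a time $t$, and that of its adjoint, map $L^2$ to $H^k$ with norm at most $Ct^{-k/2}$. The pairing $\int\bs\check u\cdot\phi$ with an adjoint solution $\phi$ is constant, so the evolution also maps $H^{-3}$ to $L^2$ with norm at most $Ct^{-3/2}$. Hence, for $j=0,1$,
\[
\norm{\check u(\eps+t)}_{H^j}\le C\eps^{-1}t^{-j/2}\min\{1,(N^2t)^{-3/2}\},\qquad\norm{\check u}_{L^1H^j}\le C\eps^{-1}N^{j-2}=CN^j/M.
\]
Let $u_2=\chi_T(t)\check u$, where $\chi_T$ is smooth, equals $1$ for $t\le T/4$ and vanishes for $t\ge T/2$. Let $\overline L_1(\rho_2,u_2)=0$ with $\rho_2(T)=0$. Then $\norm{\rho_2}_{L^\infty H^j}\le CN^j/M$ for $j=0,1$. Moreover,
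\[
\overline L_2(\rho_2,u_2)\equiv\bs\chi_T'\check u+\rho_2(\partial_t\by+\by\cdot\nabla\by),
\]
and the right-hand side is $O(1/M)$ in $L^2L^2$ and vanishes for $t\ge T/2$. The $\mathcal X$-norm of $(\rho_2,u_2)$ on $(\eps,T)$ is $O(\eps^{-2})$.

\smallskip
{\bf The source on $(\eps,T)$.}
Let $(\rho_3,u_3)$ be given by Lemma \ref{Slow} for $1_{t>\eps}f$. On $(\eps,T)$ we set $(\rho,u)=(\rho_2+\rho_3,u_2+u_3)$. On $(0,1)$ we define
\[
z_2(\tau)=\tau\big(\rho_2(\eps)\circ\Phi_\tau^{-1},\ \eps e^{(1-\tau)\Delta}u_3(\eps)\big).
\]
Since $\norm{u_3(\eps)}_{H^1}\le C$, we have $\mathcal L_\eps z_2=O(1/M+\eps)$ in $L^2L^2$. For $z=z_1+z_2+z_3$ to match $(\rho,\eps u)$ at $t=\eps$, it remains to solve, with a small error in the equation,
\begin{equation}\label{z3}
\mathcal L_\eps z_3\equiv g_3:=(0,M\Pi_Nv_1)\ \text{ in }B_1,\qquad z_3(0)=0,\qquad z_3(1)=(\rho_3(\eps),-\Pi_Nv_1(1)).
\end{equation}

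\smallskip
{\bf The low frequencies.}
Set $N_1=2N\sup|\nabla\Phi|$ and
\[
w(\xi)=\big(1+(|\xi|-N_1)_+\big)^2,\qquad\norm z_w=\norm{w\widehat z}_{\ell^2}.
\]
We have $w(\xi)\le w(\xi')(1+|\xi-\xi'|)^2$. The Fourier matrix of a pseudodifferential operator of order $n$ is bounded by $C_k\langle\xi'\rangle^n\langle\xi-\xi'\rangle^{-k}$ for every $k$. By Schur's test, $\mathcal B$ and $\mathcal C$ have norm at most $C$ for $\norm\cdot_w$, and $\eps\mathcal A\Pi_{2N_1}$ has norm at most $CM$.

If $|\xi'|\le N$ and $|\xi|\ge N_1$, integrations by parts bound the $\xi$-th Fourier coefficient of $e^{i\xi'\cdot\Phi_\tau}$ by $C_k|\xi|^{-k}$. Hence $\norm{(\Pi_Nv)\circ\Phi_\tau}_w\le C\norm v_{L^2}$, and $\int_0^1\norm{g_3\circ\Phi}_w^2\le C$ by \eqref{v1a}. The final datum in \eqref{z3} also has $\norm\cdot_w$-norm at most $C$, because $\norm{\rho_3(\eps)}_{H^2}\le C$.

Now solve \eqref{ODE} with source $g_3$ and with $\mathcal A$ replaced by $\mathcal A\Pi_{2N_1}$. We do this forward from $0$, which gives $\tilde z_-$, and backward from the final datum, which gives $\tilde z_+$. Then $\sup_\tau\norm{\tilde z_\pm}_w+\norm{\partial_\tau\tilde z_\pm}_{L^2L^2}\le C_M$. Consequently
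\begin{equation}\label{zpm}
\norm{z_\pm}_{L^\infty H^j}\le C_M\eps^{-j/2}\quad(j=0,1,2),\qquad\norm{\partial_\tau z_\pm}_{L^2L^2}\le C_M\eps^{-1/2}.
\end{equation}
Since $w(\xi)\ge|\xi|^2/4$ for $|\xi|\ge2N_1$, we also have $\norm{({\rm Id}-\Pi_{2N_1})\tilde z_\pm}_{H^2}\le C_M$. So $\mathcal L_\eps z_\pm\equiv g_3$ up to an error at most $C_M\eps$ in $L^2L^2$. Lemma \ref{Glue} yields $z_3$ which obeys \eqref{zpm}, has the end values in \eqref{z3}, and solves the equation in \eqref{z3} up to an error at most $C_M\eps^{1/2}$.

\smallskip
{\bf Conclusion.}
The sum $z=z_1+z_2+z_3$ satisfies $\norm z_{L^2H^1}+\norm{\partial_\tau z}_{L^2L^2}\le C_M\eps^{-1/2}$. The pair $(\eps L_1,\eps^2L_2)(\rho,u)$ at time $\eps\tau$ is $\mathcal L_\eps z$ with $(S,U)$ replaced by $(S^\eps,U^\eps)$. By Proposition \ref{Approx}, this replacement adds an error at most $C_M\eps^{1/2}$ in $L^2L^2$. Collecting the errors, we get
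\[
\norm{L_1(\rho,u)}_{L^1(0,\eps;L^2(B_1))}\le\frac CM+C_M\eps^{1/2},\qquad\norm{\mathcal Rf}_{\mathcal F}\le\frac14+\frac CM+C_M\eps^{1/2}.
\]
Undoing the scaling in \eqref{v1b} and \eqref{zpm}, and using the bounds on $(\rho_2,u_2)$ and $(\rho_3,u_3)$, we also get $\norm{(\rho,u)}_{\mathcal X}\le C_M\eps^{-2}$. It suffices to choose $M$ large and then $\eps$ small. \qed

\section{Proof of Theorem \ref{Main}}\label{SecMain}

In this section, constants are independent of $\eta$ and $\eps$, and we take $\delta=\eps^8$. By Proposition \ref{Approx}, $(\sigma^\eps,y^\eps)$ solves \eqref{NS} with additional right-hand sides $R_1,R_2$, which vanish for $t>\eps$ and satisfy
\[
\norm{R_1}_{L^1(0,T;L^\infty(\Omega))}+\norm{R_2}_{\mathcal F}\le C\eps^8.
\]

{\bf Lifting the initial velocity.}
Subtract from $y_0-y_*$ a combination of fixed fields, smooth on $\T$ and divergence free in $\Omega$, so as to cancel its fluxes through the components of $\partial\Omega$. The rest has a divergence free $H^1$ extension to $\T$, to which we apply the heat semigroup. Adding the combination back and multiplying by $\chi_T$, we obtain $u_\ell$ with
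\[
u_\ell(0)=y_0-y_*,\quad\dv u_\ell=0\quad\text{in }\Omega,\qquad
\norm{(0,u_\ell)}_{\mathcal X}+\norm{\dv u_\ell}_{L^\infty}+\norm{L_2(0,u_\ell)}_{\mathcal F}\le C\eps^8.
\]
Let $\norm f_{\mathcal F}\le\eps^7$ and let $(\rho,u)$ be given by Theorem \ref{Linear}, so that $\norm{(\rho,u)}_{\mathcal X}\le\eps^4$. Set
\[
\widehat u=u+u_\ell,\qquad y=y^\eps+\widehat u,\qquad\widehat D=\partial_t+y\cdot\nabla.
\]

{\bf Construction of the density.}
We have $y\in L^2H^2$, and $y$ and $\dv y$ are bounded by $C$ in $L^1L^\infty$. By \cite{DL}, transport equations along $y$ on $\T$ have unique bounded solutions. These are continuous in time with values in $L^2$, and obey the product rule and the usual $L^2$ and $L^\infty$ estimates. They depend continuously in $L^2$ on $y$, $\dv y$ and the source, when these converge in $L^1$ with the above bounds.

Take $\chi_0\in C_c^\infty(B_1;[0,1])$ with $\chi_0=1$ on $\Omega$. Solve on $\T$
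\[
\widehat D\rho_\pm=\rho\,y\cdot\nabla\chi_0-\chi_0\widehat u\cdot\nabla\sigma^\eps-1_\Omega R_1,\qquad\rho_-(0)=1_\Omega(\sigma_0-\sigma_*),\qquad\rho_+(T)=0.
\]
On $[\eps/3,2\eps/3]$, solve $\widehat D\widehat\chi=0$ with $\widehat\chi(2\eps/3)=\chi_0$. On this interval, $y-30e_1/\eps=O(\eps)$ in $L^1L^\infty$, so $\widehat\chi(\eps/3)$ vanishes in $\Omega$. Extend $\widehat\chi$ by $0$ for $t<\eps/3$ and by $1$ for $t>2\eps/3$. Then $\widehat D\widehat\chi=0$ in $\Omega_T$. Set
\[
\widehat\rho=(1-\widehat\chi)\rho_-+\widehat\chi\rho_+,\qquad\sigma=\sigma^\eps+\widehat\rho.
\]
In $\Omega_T$ we have $\widehat D\sigma=\overline f_\sigma$ and $\dv y=0$, and $(\sigma,y)$ satisfies \eqref{Ends}.

The source of $\rho_\pm$, multiplied by $\omega$, is $O(\eps^4)$ in $L^1L^\infty$. Moreover,
\[
\widehat D(\rho_\pm-\chi_0\rho)=-\chi_0\big(L_1(\rho,u)+\widehat u\cdot\nabla\rho+u_\ell\cdot\nabla\sigma^\eps\big)-1_\Omega R_1,
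\]
and this, multiplied by $\omega^2$, is $O(\eta\eps^7+\eps^8)$ in $L^1L^2$. Since $\omega$ is increasing and $\rho_-$ is only used for $t<\eps$, we obtain
\begin{equation}\label{rhohat}
\norm{\omega\widehat\rho}_{L^\infty(\Omega_T)}\le C\eps^4,\qquad\norm{\omega^2(\widehat\rho-\rho)}_{L^\infty(0,T;L^2(\Omega))}\le C(\eta\eps^7+\eps^8).
\end{equation}
In particular, $\inf\sigma>0$ for small $\eps$.

\smallskip
{\bf The fixed point.}
Expanding the momentum equation in $\Omega_T$ gives
\[
\sigma\widehat Dy-\nu\Delta y-\overline f_y\equiv f-\mathscr F(f),
\]
where
\[
-\mathscr F(f)=\mathcal Rf+R_2+L_2(0,u_\ell)+(\widehat\rho-\rho)D^\eps y^\eps+\widehat\rho\,(D^\eps\widehat u+\widehat u\cdot\nabla y^\eps)+\sigma\,\widehat u\cdot\nabla\widehat u.
\]
For $t<\eps$ we have $|y^\eps|+|\nabla y^\eps|\le C\eps^{-1}$ and $|D^\eps y^\eps|\le C\eps^{-2}$, and for $t>\eps$ these quantities are bounded. By \eqref{rhohat} and $e^\varphi\le\omega^2$, the fourth term is thus $O(\eta\eps^7+\eps^8)$ in $\mathcal F$, and the last two are $O(\eps^8)$. Hence
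\[
\norm{\mathscr F(f)}_{\mathcal F}\le\big(\tfrac12+C\eta+C\eps\big)\eps^7.
\]
We choose $\eta$ and then $\eps$ small, so that $\mathscr F$ maps the closed ball of radius $\eps^7$ to itself.

Let $f_n\rightharpoonup f$ in this ball. Then $(\rho_n,u_n)$ converges weakly. By the Aubin-Lions lemma, $\rho_n\to\rho$ in $L^2L^2$ and $u_n\to u$ in $L^2H^1$. The stability of transport equations gives $\widehat\rho_n\to\widehat\rho$ in $L^2(\Omega_T)$, with a uniform $L^\infty$ bound. Thus $\mathscr F(f_n)\to\mathscr F(f)$ in distributions, hence weakly in $\mathcal F$. The ball is convex, and compact and metrizable for the weak topology. The Schauder-Tychonoff theorem provides a fixed point, and the corresponding $(\sigma,y)$ is the required solution. \qed

\section{Proof of Theorem \ref{Rough}}\label{SecRough}

By Theorem \ref{Main}, it is enough to reach a smooth state at some time $t_1\le T/2$.

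\subsection{One acceleration cycle}

We work on a torus of side $L\ge40$, to be chosen last. No constant depends on $L$. Let $a=\frac12\inf\sigma_0$. Extend $\sigma_0$ by $a$, and extend $y_0$ to a divergence free $H^1$ field supported in $B_1$. We solve the non-homogeneous Navier-Stokes equations on this torus with the force $\overline f_y+ac''(t)e_1$, where $c''$ is piecewise constant. The added force is a gradient in $\Omega$, so \eqref{NS} holds there.

We use the following classical facts for densities bounded above and away from zero \cite{AKM,Lions}. For $L^2$ velocities there is a global weak solution satisfying the energy inequality, and functions of its density are transported. For $H^1$ velocities there is a local strong solution, which is global if $d=2$.

The relative velocity $v=y-c'e_1$ solves
\begin{equation}\label{Rel}
\sigma(\partial_tv+y\cdot\nabla v)-\nu\Delta v\equiv\overline f_y-(\sigma-a)c''e_1.
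\end{equation}
Its energy inequality follows from that of $y$ and the balances of mass and momentum. The density takes values in $\{a\}\cup[2a,\sup\sigma_0]$. The density $\mu=\sigma1_{\sigma>a}$ of the original fluid is transported, and
\[
0\le\sigma-a\le\vartheta\mu,\qquad\vartheta=1-a/\sup\sigma_0<1.
\]
A \emph{reset} consists in replacing $\sigma$ by $a$ outside $\Omega$ and restarting. It changes nothing in $\Omega$, and increases neither $\int\mu$ nor $\int\sigma|v|^2$. A state has \emph{type} $(m,V)$ if $\sigma=a$ outside $\Omega$, $\int\mu\le m$ and $\norm{\sqrt\sigma y}_{L^2}\le V$. We always take $V\ge1$.

Start from such a state, at a time which we call $0$, with $c(0)=c'(0)=0$. Let $h\le1$ and $W>4/h$. A \emph{cycle} consists in taking $c''=W/h$ for a time $h$, resetting, taking $c''=-W/h$ for a time $h$, and resetting again.

\begin{lemma}\label{Cycle}
If $L\ge Wh+40$, the cycle ends in a state of type $(m',V')$, where $V'=V+Ch+2W\sqrt m$ and
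\begin{align}
(Wh/2-2)\,m'^{1/2}&\le(V+Ch)h+\vartheta\sqrt m\,Wh/2,\label{p2}\\
(Wh/2-2)\,m'^{1/6}&\le Ch^{1/2}V'.\label{p6}
\end{align}
\end{lemma}

\begin{proof}
We have $\norm{(\sigma-a)/\sqrt\sigma}_{L^2}\le\vartheta\sqrt m$. The energy inequality for \eqref{Rel} gives
\[
\norm{\sqrt\sigma v(t)}_{L^2}\le V+Ch+\vartheta\sqrt m\int_0^t|c''|,\qquad\norm v_{L^2(0,h;H^1)}\le CV'.
\]
Let $\ell(t,x)={\rm dist}(x-c(t)e_1,B_1)$. Then $|\partial_t\ell+y\cdot\nabla\ell|\le|v|$, and $\mu\ell=0$ at $t=0$. Test the equation of $\mu$ with $\ell^p$ and use H\"older's inequality. Since $\ell(h,\cdot)\ge Wh/2-2$ in $\Omega$, the mass $m'=\int_\Omega\mu(h)$ satisfies
\begin{equation}\label{Moment}
(Wh/2-2)\,m'^{1/p}\le\Big(\int\mu\ell^p(h)\Big)^{1/p}\le\int_0^h\norm{\mu^{1/p}v}_{L^p}\,dt.
\end{equation}
Taking $p=2$ gives \eqref{p2}. Taking $p=6$ and using $H^1\subset L^6$ gives \eqref{p6}. After the first reset, $\int\mu$ does not exceed $m'$.
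\end{proof}

\subsection{Expelling the original fluid}

{\bf Making the mass small.}
Given any $h$, \eqref{p2} yields $\sqrt{m'}\le\frac{1+\vartheta}2\sqrt m$ for large $W$. So for every $m_0>0$, finitely many cycles of total duration at most $T/8$ lead to a state of type $(m_0,V_0)$, for some $V_0$.

\smallskip
{\bf Reducing the mass with bounded energy.}
For $m\le m_0$, take $h=m^{1/6}$ and $W=Vm^{-1/3}$. If $m_0$ is small, independently of $V$, then $Wh\ge8$ and Lemma \ref{Cycle} gives
\[
V'\le(1+Cm^{1/6})V,\qquad m'\le Ch^{-3}m^2=Cm^{3/2}\le m/2.
\]
We iterate with $m=2^{-k}m_0$. The product of the factors $1+Cm^{1/6}$ converges, and the total duration is at most $Cm_0^{1/6}\le T/8$ for small $m_0$. Hence there is $V_*$ such that, for every $m>0$, a state of type $(m,V_*)$ is reached before time $T/4$. The finitely many parameters used do not depend on $L$, so this holds for all large $L$.

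\smallskip
{\bf Conclusion.}
Let the fluid evolve with $c=0$. By the energy inequality, within a time $T/8$ it passes through a state with $\norm y_{H^1}\le V_1$, where $V_1$ is independent of $m$ and $L$. We reset there and continue with a strong solution.

Suppose that $\norm{(\sigma-a)c''}_{L^2}\le1$. In the frame $x-c(t)e_1$, \eqref{Rel} is the Navier-Stokes system with a force bounded in $L^2$. The multiplier $\partial_tv$ and the Stokes estimate give
\[
\frac d{dt}\norm{\nabla v}_{L^2}^2+\frac1C\norm{\nabla^2v}_{L^2}^2\le C\big(1+\norm v_{H^1}^6\big).
\]
So there is $h\le T/16$, independent of $m$ and $L$, such that the solution stays strong for a time $h$ and $\int_0^h\norm v_{L^\infty}\le1$. We take $W=8/h$ and $c''=W/h$. We then fix $m$ so small that $\norm{(\sigma-a)c''}_{L^2}\le1$ does hold, and finally we fix $L$.

Letting $p\to\infty$ in \eqref{Moment}, where now $Wh/2-2=2$, shows that $m'=0$. After a reset, the density equals $a$ on the whole torus. We continue with $c''=0$. The velocity is then a strong solution of the homogeneous Navier-Stokes equations with a smooth force, so it is smooth shortly afterwards, at a time $t_1\le T/2$. \qed

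\appendix

\section{Proof of Theorem \ref{Dense}}\label{AppA}

Set $\gamma=1/\rho$. For divergence free $w,w'\in H^{16}$, we have $b_i=\partial_j\big(\rho(w_jw_i'-w_j'w_i)\big)$, so $\dv b=0$. We also have the identity
\[
\rot(w\cdot\nabla a)_{ki}=w\cdot\nabla(\rot a)_{ki}+\partial_kw\cdot\nabla a_i-\partial_iw\cdot\nabla a_k.
\]
With the div-curl estimate, it shows that $b(\D_\rho g,\D_\rho g')\in H^{16}$ for smooth $g,g'$. It also shows the following:
\begin{itemize}
\item[$(*)$] Where $\rho w$ and $\rho w'$ are gradients, $b$ and $\rot b$ are bilinear in $(w,\nabla w)$ and $(w',\nabla w')$, with coefficients in $H^{15}$.
\end{itemize}

{\bf Duality.}
Let $l$ be a continuous linear form vanishing on the span, and let $F=l\circ\D_\rho\in H^{-16}$. Since $\D_\rho(\rho w)=w$ when $\dv w=0$, it suffices to prove that $F=0$. As $F$ vanishes on gradients and on $\mathcal G$, it is divergence free and supported in $\overline{B_1}$. We view it as a distribution on $\R^d$.

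Let $\phi\in H^{17}(B_3)$ solve $\dv(\gamma\nabla\phi)=0$. Extend $\phi$ and $w=\gamma\nabla\phi$ from $B_{5/2}$ to $\T$, keeping $\dv w=0$. Then $w=\D_\rho g$, where $g=\rho w-\nabla\phi\in H^{16}$ vanishes in $B_{5/2}$. The mollifications of $g$ belong to $\mathcal G$ and vanish in $B_2$. By $(*)$, the corresponding fields $b$ converge in $H^{16}$ near $\overline{B_1}$. Hence, for any two complex solutions $\phi,\phi'$,
\begin{equation}\label{Orth}
\langle F,b\rangle=0,\qquad b_i=\partial_j\big(\gamma(\partial_j\phi\,\partial_i\phi'-\partial_j\phi'\,\partial_i\phi)\big).
\end{equation}

{\bf Exponential solutions.}
We use the following result \cite{SU,Hahner}; the periodic construction of \cite{Hahner} applies for all $d\ge2$. If $q\in H^k(B_4)$ with $k>d/2$, then for all large $\zeta\in\mathbb C^d$ with $\zeta\cdot\zeta=0$, the equation $\Delta u=qu$ has a solution $e^{\zeta\cdot x}(1+r)$ with $\norm r_{H^k(B_4)}\le C/|\zeta|$. With $q=\gamma^{-1/2}\Delta\gamma^{1/2}$, it gives solutions
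\begin{equation}\label{CGO}
\phi_\zeta=e^{\zeta\cdot x}a_\zeta,\qquad\norm{a_\zeta-\gamma^{-1/2}}_{H^{14}(B_4)}\le C/|\zeta|.
\end{equation}
The amplitude solves $\dv(\gamma\nabla a_\zeta)+2\gamma\zeta\cdot\nabla a_\zeta+(\zeta\cdot\nabla\gamma)a_\zeta=0$. By interior regularity,
\begin{equation}\label{CGO2}
\norm{a_\zeta}_{H^{14+j}(B_3)}\le C|\zeta|^j,\qquad j=0,\dots,3.
\end{equation}

{\bf Regularity of $F$.}
Let $\xi\in\R^d$ be large and let $p\perp\xi$ be a unit vector. Use \eqref{Orth} with $\phi_\zeta$ and $\phi_{\zeta'}$, where $\zeta=(|\xi|p-i\xi)/2$ and $\zeta'=(-|\xi|p-i\xi)/2$. By \eqref{CGO},
\[
e^{i\xi\cdot x}b=\tfrac12|\xi|^3p+O(|\xi|^2)\quad\text{in }H^{12}(B_3).
\]
By $(*)$ and \eqref{CGO2}, $e^{i\xi\cdot x}b$ and $e^{i\xi\cdot x}\rot b$ are $O(|\xi|^6)$ in $H^{15}(B_3)$. So $e^{i\xi\cdot x}b=O(|\xi|^7)$ in $H^{16}(B_2)$. After a cut-off, we obtain
\[
p\cdot\widehat F(\xi)=\langle F,e^{-i\xi\cdot x}R\rangle,\qquad\norm R_{H^{12}(\R^d)}\le C|\xi|^{-1},\quad\norm R_{H^{16}(\R^d)}\le C|\xi|^4.
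\]
The pairing is bounded by $C\int|\widehat F(\xi-\eta)||\widehat R(\eta)|\,d\eta$. Split this integral at $|\eta|=|\xi|/2$, and note that $|\xi-\eta|\le3|\eta|$ on the outer part. Since $\xi\cdot\widehat F(\xi)=0$, we get
\begin{equation}\label{Boot}
|\widehat F(\xi)|\le C|\xi|^{-1}\sup_{|\eta|\le|\xi|/2}|\widehat F(\xi-\eta)|+C\norm F_{H^{-16}}|\xi|^4.
\end{equation}
As $\widehat F$ has polynomial growth, finitely many iterations give $|\widehat F|\le C\langle\xi\rangle^4$. Hence $F\in H^{-6}$. The outer part is then at most $C\norm F_{H^{-6}}|\xi|^{-6}\norm R_{H^{12}}$, so the last term in \eqref{Boot} can be replaced by $C|\xi|^{-7}$. Iterating again gives $|\widehat F|\le C\langle\xi\rangle^{-7}$. In particular $F\in C^3$. It remains to show that $\rot F=0$.

\smallskip
{\bf The case $d=3$.}
Identify $\rot$ with the usual curl and set $G=\rot(\gamma\rot F)$. Since $\nabla\phi\times\nabla\phi'=\rot(\phi\nabla\phi')$, \eqref{Orth} becomes $\int\phi\,G\cdot\nabla\phi'=0$. Fix $\xi\neq0$ and an orthonormal pair $p,p'\perp\xi$. Take
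\[
\zeta'=-i\xi/2+np+i(n^2-|\xi|^2/4)^{1/2}p',\qquad\zeta=-i\xi-\zeta'.
\]
Dividing by $n$ and letting $n\to\infty$, we find $(p+ip')\cdot\widehat{\rho G}(\xi)=0$. The same holds with $-p'$, so $\rho G$ is a gradient. As $G$ is divergence free and compactly supported, $\int\rho|G|^2=0$. Finally, $\int\gamma|\rot F|^2=\int G\cdot F=0$.

\smallskip
{\bf The case $d=2$.}
We use the complex variable $z$ and set $q=-\partial\log\sqrt\gamma$. Suppose that $f=(f_1,f_2)\in L^2(B_4)$ solves
\begin{equation}\label{Dirac}
\overline\partial f_1=qf_2,\qquad\partial f_2=\overline qf_1.
\end{equation}
Then $\overline\partial(f_1/\sqrt\gamma)=\partial(f_2/\sqrt\gamma)$ and $\overline\partial(\sqrt\gamma f_1)+\partial(\sqrt\gamma f_2)=0$. So $f=\sqrt\gamma(\partial\phi,\overline\partial\phi)$ with $\dv(\gamma\nabla\phi)=0$, and $\phi\in H^{17}(B_3)$. With $k=\partial_1F_2-\partial_2F_1$, \eqref{Orth} gives
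\begin{equation}\label{Orth2}
\int k\,(f_1f_2'-f_2f_1')=0
\end{equation}
for any two solutions of \eqref{Dirac}. We cut off $q$ between $B_4$ and $B_5$, and take norms on $B_5$.

Fix $z_0\in\overline{B_1}$. For large $n$, put $\Theta=n(z-z_0)^2$ and $E=e^{\Theta-\overline\Theta}$, so that $|E|=1$. Every $h\in W^{1,4}$ compactly supported in $B_5$ admits a decomposition
\begin{equation}\label{Split}
Eh=\overline\partial h_1+h_2,\qquad\norm{h_1}_{L^4}+\norm{h_2}_{L^{4/3}}\le Cn^{-3/4}\norm h_{W^{1,4}}.
\end{equation}
Indeed, let $\chi$ be a cut-off around $z_0$ at scale $n^{-1/2}$, and take
\[
h_0=-\frac{(1-\chi)h}{2n(\overline z-\overline z_0)},\qquad h_1=Eh_0,\qquad h_2=E(\chi h-\overline\partial h_0).
\]
The bounds follow from $W^{1,4}\subset L^\infty$ and H\"older's inequality. The same holds with $E^{-1}$ in place of $E$, or $\partial$ in place of $\overline\partial$.

The Cauchy transforms $\partial^{-1}$ and $\overline\partial^{-1}$ map $L^{4/3}$ to $L^4$ and $L^4$ to $W^{1,4}$. By \eqref{Split}, the operator $m\mapsto\partial^{-1}(\overline qEm)$ has norm $O(n^{-3/4})$ from $W^{1,4}$ to $L^4$. A Neumann series therefore solves
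\[
m_1=1+\overline\partial^{-1}(qE^{-1}m_2),\qquad m_2=\partial^{-1}(\overline qEm_1),\qquad\norm{m_1-1}_{W^{1,4}}+\norm{m_2}_{L^4}\le Cn^{-3/4}.
\]
Then $f=(e^\Theta m_1,e^{\overline\Theta}m_2)$ solves \eqref{Dirac}. Repeat the construction with $-\Theta$ and apply the symmetry $(f_1,f_2)\mapsto(\overline f_2,\overline f_1)$. This gives a solution $f'=(e^{-\Theta}m_1',e^{-\overline\Theta}m_2')$ with $\norm{m_1'}_{L^4}+\norm{m_2'-1}_{W^{1,4}}\le Cn^{-3/4}$. Now \eqref{Orth2} reads
\[
\int kE=\int kE^{-1}m_2m_1'-\int Ek(m_1m_2'-1).
\]
Both terms on the right are $O(n^{-3/2})$, the second one by \eqref{Split}. On the other hand $\widehat k\in L^1$, and stationary phase gives $n\int kE\to\frac\pi2k(z_0)$. Hence $k=0$. \qed

\section{Proof of Lemma \ref{Slow}}\label{AppB}

Extend $\bs$ to a smooth positive function for $t\in[-4,T]$, and let $\mathcal Q_j=(-j,T)\times B_j$. On $\mathcal Q_4$, set
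\[
\theta=(T-t)^{-2},\qquad\varphi=s\theta(K-e^{\lambda x_1}),\qquad\kappa=|\nabla\varphi|=s\lambda\theta e^{\lambda x_1},\qquad\omega=e^{sK\theta/2}.
\]
We first choose $\lambda$ large. We then choose $K\ge8e^{4\lambda}$ so large that
\begin{equation}\label{Mono}
\partial_t\varphi+\by\cdot\nabla\varphi\ge0\quad\text{in }(0,T)\times B_1.
\end{equation}
Finally we choose $s$ large. Note that $\frac78sK\theta\le\varphi\le sK\theta$. As $s\to\infty$, we have $\inf\kappa\to\infty$ and $|\partial_t\varphi|+|\partial_t\kappa|=o(\kappa^{3/2})$ uniformly. Except in the last paragraph, $C$ is independent of $\lambda,K,s$.

\smallskip
{\bf A Carleman estimate.}
Let $P=\alpha\partial_t-\Delta$, where $\alpha=0$ or $\alpha=\bs/\nu$. Let $n\in[0,2]$, $z\in C_c^\infty(\mathcal Q_4)$ and $w=\kappa^ne^{-\varphi}z$. Then
\[
-\kappa^ne^{-\varphi}P^*z=P_1w+P_2w+o\big(\kappa^{3/2}|w|+\kappa^{1/2}|\nabla w|\big),
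\]
where $P_1w=\alpha\partial_tw-2\kappa\partial_1w-2\lambda\kappa w$ and $P_2w=\Delta w+\kappa^2w$. Integrations by parts give
\begin{multline*}
\iint P_1w\,P_2w=\lambda\iint\big(\kappa|\nabla w|^2+2\kappa|\partial_1w|^2+(\kappa^3-\lambda^2\kappa)w^2\big)\\
+\iint\Big(\tfrac12\partial_t\alpha|\nabla w|^2-\tfrac12\partial_t(\alpha\kappa^2)w^2-\partial_tw\,\nabla\alpha\cdot\nabla w\Big).
\end{multline*}
Since $|\nabla\alpha|\le C\alpha$, we have $|\partial_tw\nabla\alpha|\le C(|P_1w|+\kappa|\nabla w|+\lambda\kappa|w|)$. The last integral is thus at most $\frac14\iint|P_1w|^2+C\iint(\kappa|\nabla w|^2+\kappa^3w^2)$ in absolute value. For large $\lambda$, and then large $s$, we conclude that
\begin{equation}\label{Carleman}
\lambda^{1/2}\norm{\kappa^{n+3/2}e^{-\varphi}z}_{L^2}\le C\norm{\kappa^ne^{-\varphi}P^*z}_{L^2}.
\end{equation}

{\bf Scalar equations.}
Write $|g|_n=\norm{\kappa^ne^\varphi g}_{L^2}$, and let $n\in\{0,1/2\}$. By \eqref{Carleman} with exponent $-n-3/2$, whose proof is identical, and the Riesz theorem, there is a linear map $g\mapsto h$ such that $Ph=g$ and $|h|_{n+3/2}\le C\lambda^{-1/2}|g|_n$ on $\mathcal Q_4$. On parabolic cylinders of radius $1/\kappa$, both $\kappa$ and $e^\varphi$ vary by bounded factors. Summing the standard interior estimates over such cylinders, and using $\kappa\ge\lambda$, we get
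\begin{equation}\label{Solve}
|h|_{n+3/2}+|\nabla h|_{n+1/2}+|\nabla^2h|_{n-1/2}+|\alpha\partial_th|_{n-1/2}\le C\lambda^{-1/2}|g|_n,
\end{equation}
where the left-hand side is taken on $\mathcal Q_3$.

\smallskip
{\bf Construction of $(\rho,u)$.}
Extend $f$ by zero and normalize $|f|_0=1$. Solve $\Delta h=f$ using \eqref{Solve} with $n=0$, and set $G_{ij}=\partial_jh_i-\partial_ih_j$. On $\mathcal Q_3$,
\[
\dv G\equiv f,\qquad|G|_{1/2}+|\nabla G|_{-1/2}\le C\lambda^{-1/2}.
\]
Next solve $\bs\partial_t\Psi-\nu\Delta\Psi=1_{\mathcal Q_3}G$, with $\Psi$ antisymmetric, using \eqref{Solve} with $n=1/2$. On $\mathcal Q_3$,
\[
|\Psi|_0+|\nabla\Psi|_0+|\nabla^2\Psi|_0+|\partial_t\Psi|_0\le C/\lambda.
\]
Let $u=\dv(\chi\Psi)$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Then $\dv u=0$. Let $\overline L_1(\rho,u)=0$ with $\rho(T)=0$. This density is supported in $B_1$. Integrating along the characteristics and using \eqref{Mono} gives $|\rho|_0\le C|u|_0\le C/\lambda$. In $\Omega_T$ we have $\overline L_2(\rho,u)\equiv f+E$, with
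\[
E=-\partial_t\Psi\,\nabla\bs+\bs(\by\cdot\nabla u+u\cdot\nabla\by)+\rho(\partial_t\by+\by\cdot\nabla\by).
\]
Hence $|E|_0\le C/\lambda\le1/4$ for large $\lambda$.

\smallskip
{\bf Regularity.}
The parameters are now fixed. Let $\omega_1=e^{3sK\theta/4}$. Since $\varphi\ge\frac78sK\theta$, the functions $\omega_1G$, $\omega_1\Psi$ and $\omega_1'\Psi$ are bounded in $L^2H^1$ on $\mathcal Q_3$. By interior parabolic regularity, $\omega_1\Psi$ is bounded in $L^2H^3\cap H^1H^1$ on $\mathcal Q_2$. So $\omega_1u$ is bounded in $L^2H^2\cap H^1L^2$. Since $\omega_1$ is increasing, the transport equation then bounds $\omega_1\rho$ in $L^\infty H^2$ and $\partial_t\rho$ in $L^2L^2$. As $\omega_1=\omega^{3/2}$, the estimate in $\mathcal X$ follows. \qed

\end{document}
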